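\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}_p}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\newtheorem*{main}{Theorem 1}\newtheorem*{maincor}{Corollary 2}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{Integral local-global compatibility without self-duality when $\ell\neq p$}
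\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be any regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real or CM field. We prove that, for all but finitely many $p$, the monodromy predicted by the local Langlands correspondence at places $v\nmid p$ is present in full in the semisimplified reduction modulo $p$ of the Galois representation $r_p(\pi)$. This determines the action of inertia on every stable lattice in $r_p(\pi)$. We assume no self-duality, no irreducibility, and nothing about the Galois image.
\end{abstract}

\section{Introduction}

Let $F$ be a totally real or imaginary CM field, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb A_F)$. To a prime $p$ and an isomorphism $\imath:\Qb\to\mathbb C$, the papers \cite{HLTT,Sch} attach a semisimple representation $r_{p,\imath}(\pi):G_F\to\GL_n(\Qb)$. Varma \cite{Var} proved that for $v\nmid p$
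\begin{equation}\label{varma}
\WD(r_{p,\imath}(\pi)|_{G_{F_v}})^{\Frob\text{-ss}}\prec\imath^{-1}\rec_{F_v}(\pi_v|\det|_v^{(1-n)/2}),
\end{equation}
the two sides having the same semisimplification. This bounds the monodromy from above only. Even equality in \eqref{varma} would be a rational statement: the monodromy could still be divisible by $p$ on a lattice, or be lost when the reduction is semisimplified. We show that for large $p$ no such degeneration occurs.

Write the restriction to inertia of the right side of \eqref{varma} as $\bigoplus_i\theta_i\otimes\mathrm{Sp}(m_i)$, with $\theta_i$ irreducible. For large $p$ the image of $\theta_i$ has order prime to $p$, so $\theta_i$ has a unique model over $\overline{\Z}_p$. Let $J_m$ be the representation of $I_v$ on $\overline{\Z}_p^m$ which factors through $t_p:I_v\to\Z_p$ and sends a generator to a unipotent Jordan block.

\begin{main}
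There is a constant $p_0(\pi)$ such that for all $p>p_0(\pi)$, all $\imath$ and all finite $v\nmid p$, the semisimplified reduction of $r_{p,\imath}(\pi)$ satisfies
$$\bar r_{p,\imath}(\pi)|_{I_v}\cong\bigoplus_i\theta_i\otimes J_{m_i}\otimes\overline{\F}_p .$$
Moreover, every $G_F$-stable $\overline{\Z}_p$-lattice $\Lambda\subset r_{p,\imath}(\pi)$ satisfies $\Lambda|_{I_v}\cong\bigoplus_i\theta_i\otimes J_{m_i}$, and \eqref{varma} is an isomorphism.
\end{main}

\begin{maincor}
For all but finitely many $p$, the prime-to-$p$ Artin conductor of $\bar r_{p,\imath}(\pi)$ is equal to the conductor of $\pi$.
\end{maincor}

Some primes must be excluded from the integral statements: for an elliptic curve with multiplicative reduction at $v$, they fail when $p$ divides the valuation of the $j$-invariant. We prove nothing at the excluded primes, even rationally, and we do not address the semisimplicity of Frobenius.

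For conjugate self-dual $\pi$, equality in \eqref{varma} is due to Taylor--Yoshida and Caraiani \cite{TY,Car}. Beyond that case, Allen--Newton \cite{AN} prove equality for $n=2$, weight zero and a density one set of $p$. Yang \cite{Yang} treats ordinary cases in rank two. Matsumoto \cite{Mat} treats ordinary cases in any rank, and positive density sets of $p$ for self-dual $\pi$ or sufficiently regular weight. These arguments use potential automorphy and need $\bar r_{p,\imath}(\pi)$ to be irreducible. Hevesi \cite{Hev} extends the semisimplified form of \eqref{varma} to torsion classes, and \cite{AHTW} proves its analogue for $v\mid p$. For elliptic modular forms, Corollary 2 follows from Ribet's level lowering theorem \cite{Rib}.

We now outline the proof. We replace $r=r_{p,\imath}(\pi)$ by $R=\Ind_E^F(r\otimes\psi)$, for an abelian extension $E/F$ and a Hecke character $\psi$ chosen independently of $p$. Then $R$ comes from a cuspidal representation $\Pi$, which for large $p$ is congruent to nothing else of its level. Hence the Hecke algebra at any Taylor--Wiles level is generated by the diamond operators, with few relations. Since $\Pi$ is induced, the relations can be chosen invariant under twisting by characters of $\Gal(E/F)$. They therefore do not obstruct first-order deformations in non-invariant directions.

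These deformations play the role of Flach's classes \cite{Fla}. They show that certain Selmer groups of $\End(r)\otimes\psi^\sigma/\psi$, and of its deformations, can be non-zero only for local reasons. On the other hand, such a Selmer group is the kernel of a square matrix. A loss of monodromy at one point of the family therefore makes it non-zero along a whole divisor. Intersecting enough of these divisors contradicts a dimension bound.

We use patching in the form given by Calegari--Geraghty \cite{CG}, with ultrafilters as in \cite{Sch2,Swe}. Its use for Selmer groups without residual hypotheses goes back to Newton--Thorne \cite{NT}; see also \cite{AHTW2}. Tensoring with an induced representation is an idea of Harris \cite{Har}, lowering Selmer ranks by twisting is in the spirit of Mazur--Rubin \cite{MR}, and \S\ref{shift} adapts the degree shifting of \cite{ACC}.

\section{Notation and Conventions}

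We assume $n\geq2$. ``Large $p$'' means larger than a constant depending only on data chosen independently of $(p,\imath)$. We let $\cO$ be the integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. The cyclotomic character is $\epsilon$, complex conjugation is $c$, and $\bar\rho$ is the semisimplified reduction of $\rho$. We write $h^i=\dim H^i$.

We order partitions by dominance, written $\preceq$. The partition $\mu^m$ is $\mu$ with each part repeated $m$ times. The Jordan type of the monodromy of a local representation $\rho$ is $\mu(\rho)$.

A finite Galois module is called \emph{FL} if, at each place above $p$, it is a subquotient of a crystalline representation with weights in $[-C,C]$. Here $C$ is independent of $p$; we enlarge it finitely often to accommodate tensor products. For large $p$ Fontaine--Laffaille theory applies (see \cite[\S2.4.1]{CHT}). In particular, a lattice with FL quotients is crystalline, and its Hodge--Tate weights are determined by its reduction. The \emph{faithful algebra} of a pseudocharacter $\vartheta:\Gamma\to A$ is $A[\Gamma]/\ker\vartheta$. We call $\vartheta$ FL if its faithful algebra over each finite quotient of $A$ is FL as a left module.

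\section{Recollections}

\subsection{Galois representations}
Besides \eqref{varma}, we use the following for every regular algebraic cuspidal $\pi$ over a CM field. If $u\mid p$ and $\pi_u$ is unramified, then $r_{p,\imath}(\pi)$ is crystalline at $u$, with the distinct Hodge--Tate weights prescribed by $\pi_\infty$ \cite[\S1.2]{AHTW}. At an unramified place $u$, any two Satake parameters satisfy \cite{JS}
\begin{equation}\label{js}|\alpha/\beta|<q_u.\end{equation}

\subsection{Generic local representations}
Let $\rho$ be a unipotently ramified representation of $G_{F_v}$, $v\nmid p$, over an algebraically closed field of characteristic $0$ or large $p$. A \emph{string} is a set $\{\alpha,q_v\alpha,\dots,q_v^j\alpha\}$. The monodromy divides the Frobenius eigenvalues into strings, whose lengths form $\mu(\rho)$. Among all divisions into strings there is one of greatest type $\mu_{\max}(\rho)$. It corresponds to the open orbit in the space of monodromy operators on $\rho^{ss}$. By local duality, $H^2(F_v,\End\rho)=0$ exactly when the conormal space to the orbit of the monodromy vanishes. So
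$$\mu(\rho)=\mu_{\max}(\rho)\iff H^2(F_v,\End\rho)=0,$$
and in this case we call $\rho$ \emph{generic}. Generic representations of $\GL_n(F_v)$ have generic parameters. Under specialization of the eigenvalues, $\mu_{\max}$ can only increase.

\subsection{Duality}
For local conditions $L_w\subset H^1(K_w,M)$ over a number field $K$, the Greenberg--Wiles formula is
\begin{equation}\label{gw}
h^1_L(M)-h^1_{L^\perp}(M^\vee(1))=h^0(M)-h^0(M^\vee(1))+\sum_w\bigl(\dim L_w-h^0(K_w,M)\bigr).
\end{equation}
Above $p$ we always take $L_w=H^1_f$. This condition is self-dual and is part of a $\delta$-functor $(H^0,H^1_f)$ on FL modules. Its term in \eqref{gw} is the number of negative Hodge--Tate weights.

\section{An induced representation}\label{aux}

Put $k=3n$, $G=(\Z/3)^k$, $m=3^k$ and $N=mn$. Call a rational prime \emph{bad} if $\pi$ ramifies above it. We make a soluble CM base change, disjoint from a suitable finite extension so that $\pi$ stays cuspidal \cite{AC}. Let $\Sigma$ be the set of places above those where the original $\pi$ ramifies. We can arrange the following.
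\begin{itemize}
\item $F$ contains imaginary quadratic fields $K_0$ and $K_1$. The bad primes are inert in $K_0$ and split in $K_1$. Also $f=[F^+:\Q]>N^2$.
\item Each original ramified place has at least $7n$ places above it.
\item For $v\in\Sigma$, $\pi_v$ has an Iwahori-fixed vector, and no ratio of its Frobenius eigenvalues is a root of unity other than $1$.
\end{itemize}
Let $\mu_v$ be the monodromy type of $\rec(\pi_v)$. Call a place \emph{split} if it is prime to $p$ and its residue characteristic splits in $K_1$.

Take cyclic cubic fields $C_0,\dots,C_k$ in which the bad primes split, with distinct prime conductors unramified in $F$. Put $E=FC_0\cdots C_k$. Replace $F$ by its compositum with a cubic subfield of $C_0\cdots C_k$ ramified at all $k+1$ conductors. Now $E/F$ is everywhere unramified with group $G$, and $\Sigma$ splits completely in it. The inertia groups at the conductors show that $\pi_E$ is cuspidal. They also show that each $\sigma\in G$ has a lift $\tilde\sigma\in G_F$ on which $r=r_{p,\imath}(\pi)$, $r^c$ and $\epsilon$ are trivial. Let $\Sigma_E$ be the set of places of $E$ above $\Sigma$.

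Choose an algebraic Hecke character $\psi$ of $E$, pure of weight $0$, with the following properties. We write $\psi^{\sigma-1}=\psi^\sigma/\psi$.
\begin{itemize}
\item[(P1)] $\psi$ is trivial at the places of $\Sigma_E$.
\item[(P2)] For $\sigma\neq1$, each Hodge--Tate weight of $\psi^{\sigma-1}$ exceeds in absolute value, by at least $2$, every difference of Hodge--Tate weights of $r$.
\item[(P3)] There is a place $u_0\notin\Sigma$ of $F$, split in $E$ and over $F^+$, such that $\psi$ ramifies at exactly one place above $u_0u_0^c$. Its order on inertia there is a prime $\ell_0>N^2$.
\end{itemize}
To obtain $\psi$, pull back a character of $K_0C_0\cdots C_k$ of weight $0$ with widely spaced infinity type. It has finite order at the places above bad primes, because these are fixed by $c$. Then twist by a character of finite order. By purity, the weights in (P2) at conjugate embeddings are opposite.

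By \cite{AC} and (P2), there is a regular algebraic cuspidal representation $\Pi$ of $\GL_N(\mathbb A_F)$, of weight $\lambda$ say, with Galois representation $R=\Ind_E^F(r\otimes\psi)$. For $v\in\Sigma$ the generic representation $\Pi_v$ has monodromy type $\mu_v^m$.

Let $K$ be the level of the new vector of $\Pi$, so that $\dim(\Pi^\infty)^K=1$. Let $X_K$ be the locally symmetric space of \cite[\S2]{ACC}. Put $l_0=Nf-1$ and $t=N(N+1)f/2-1$. The $\Pi$-part of $H^{t-i}(X_K,V_\lambda)[1/p]$ has dimension $\binom{l_0}{i}$ \cite[Lemme 3.14]{Clo}.

Consider the finitely many levels $K$ and $K^vK_v'$, where $v\in\Sigma$ and $K'_v$ is a standard parahoric. By strong multiplicity one and \cite{Fra}, finitely many Hecke operators at split places distinguish $\Pi$ from all other eigensystems in the cohomology and boundary cohomology at these levels. Let $\fm$ be the maximal ideal defined by the eigenvalues of these operators on $\Pi$ modulo $\varpi$. Fix also a prime $\ell$, completely split in $F$, above which $\Pi$ is unramified.

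Let $S$ be the set of all places above some finite set of rational primes. We take it to contain $\Sigma$, the places just used, and those where $F$, $\psi$ or $\Pi$ ramifies. From now on $p$ is large. In particular, $p$ is prime to $S$ and to the pro-orders of the groups $\GL_N(\cO_{F_u})$ for $u\in S$, our arithmetic groups have no $p$-torsion, and the following hold.
\begin{itemize}
\item[(L1)] At the levels above, $H^*(X,V_\lambda)_\fm$ is torsion-free, only $\Pi$ contributes to it, and the boundary cohomology vanishes at $\fm$.
\item[(L2)] For $v\in\Sigma$ we have $\mu_{\max}(\bar r|_v)=\mu_v$ and $\mu_{\max}(\bar R|_v)=\mu_v^m$. No ratio of eigenvalues of $\bar r(\Frob_v)$ has order between $2$ and $n$.
\item[(L3)] For $w$ above $S\setminus\Sigma$, every subquotient $M$ of $\End(\bar r)\otimes\bar\psi^{\sigma-1}$ has $H^2(E_w,M)=0$. For $u\mid\ell$, no ratio of eigenvalues of $\bar R(\Frob_u)$ equals $\ell$.
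\end{itemize}
Indeed, (L1) holds because integral cohomology is finitely generated. The other two say that finitely many algebraic numbers are non-zero modulo $\varpi$; for (L3), these numbers are non-zero by \eqref{js}.

\section{Group Theory}

\begin{lemma}\label{regular}
For large $p$ there is $g\in G_F$ with $\epsilon(g)=1$ such that $\bar r(g)^{9\cdot n!}$ and $\bar r^c(g)^{9\cdot n!}$ each have distinct eigenvalues.
\end{lemma}

\begin{proof}
It is enough to have $\bar\epsilon(g)=1$, since we can pass to the prime-to-$p$ part of $g$. Suppose this fails for infinitely many $p$, and take an ultraproduct. We get a group $H$, a representation $(\bar r,\bar r^c)$ of $H$ over an algebraically closed field of characteristic $0$, and a character $\bar\epsilon$ with kernel $H'$. Let $\mathbf G\supset\mathbf G'$ be the identity components of the Zariski closures of the images of $H$ and $H'$. Then $\mathbf G'\supset[\mathbf G,\mathbf G]$.

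If a maximal torus of $\mathbf G'$ had distinct weights on $\bar r$ and on $\bar r^c$, a Zariski-general element of $H'\cap\mathbf G'$ would do. So on one of them, say $\bar r$, there are two weights of $\mathbf G$, counted with multiplicity, whose ratio has a power that extends to a character $\nu$ of $\mathbf G/\mathbf G'$. Say it is the $a$-th power, $a\geq1$. A power of $\nu$ factors through $\bar\epsilon$.

An inertia group above $p$ is soluble. So on a subgroup of finite index in it we have $\nu=(\omega_1/\omega_2)^a$, where $\omega_1,\omega_2$ are two of the $n$ characters in the semisimplification of $\bar r$ on inertia. By Fontaine--Laffaille theory and regularity, $\omega_1/\omega_2=\omega^{\sum h_sp^s}$, where $\omega$ is a fundamental character of bounded level and the $h_s$ are bounded non-zero integers. A bounded power of this character is $\F_p^\times$-valued. This forces the $h_s$ to be equal, so $\omega_1/\omega_2=\bar\epsilon^h$ with $h\neq0$.

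Inertia surjects onto $\bar\epsilon(H)$, so $\nu\bar\epsilon^{-ah}$ has finite order. Evaluate it on a power of a fixed $\Frob_u$. We find two Satake parameters whose ratio is $q_u^{|h|}$ times a root of unity, contradicting \eqref{js}.
\end{proof}

A \emph{Taylor--Wiles element} is an element $g$ with $\epsilon(g)=1$ such that $\bar R(g)$ and $\bar R^c(g)$ each have distinct eigenvalues.

\begin{corollary}\label{tw}
Every $\sigma\in G$ is the image of a Taylor--Wiles element $g_\sigma$ which is the product of an element of $\ker\bar r$ and an $n!$-th power.
\end{corollary}

\begin{proof}
Let $I_0\subset G_E$ be the normal closure in $G_F$ of inertia at $u_0$ and $u_0^c$. It acts trivially on $r$ and $r^c$. By (P3), it acts on $\Ind\psi\oplus\Ind\psi^c$ through the full diagonal group $\mu_{\ell_0}^G\times\mu_{\ell_0}^G$. Take $g_\sigma=\gamma\tilde\sigma g^{3\cdot n!}$, with $g$ as in Lemma \ref{regular} and $\gamma\in I_0$. The eigenvalues coming from one orbit of $\sigma$ on $G$ are distinct. Since $\ell_0>N^2$, we can choose $\gamma$ to separate different orbits.
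\end{proof}

\section{Hecke Algebras away from $p$}

For a split place $u$ and $g\in W_{F_u}$, the integral Bernstein centre of $\GL_N(F_u)$ contains an element $T_{u,g}$ which acts on each irreducible $\Pi'$ by $\tr\rec(\Pi'|\det|^{(1-N)/2})(g)$ \cite{HM}. As in \cite{Var,Hev}, we use these operators at ramified places too.

A \emph{Taylor--Wiles set} is a finite $c$-stable set $Q$ of split places outside $S$ such that, for $q\in Q$, the norm of $q$ is $1$ modulo $p$ and $\bar R(\Frob_q)$ has distinct eigenvalues. We order these eigenvalues. We call $Q$ \emph{decomposed} if it splits completely in $E$. Let $\Delta_Q$ be the $p$-part of $\prod_{q\in Q}(k(q)^\times)^N$. Let $K_0(Q)\supset K_1(Q)$ be the usual levels, with $K_0(Q)$ Iwahori at $Q$ and quotient $\Delta_Q$.

Let $C_Q$ be the localization of $R\Gamma(X_{K_1(Q)},V_\lambda)_\fm$ at the ordered eigenvalues. It is a perfect complex over $\cO[\Delta_Q]$. We recall some purely local facts from \cite[\S5]{KT} and \cite[\S\S2.2, 6.5]{ACC}. The Iwahori--Hecke algebra at $q$ is $\F[\Z^N\rtimes S_N]$ modulo $\varpi$. The trace map identifies $C_Q\otimes^{L}_{\cO[\Delta_Q]}\cO$ with $C_\emptyset$, and similarly for subsets of $Q$, for other tame levels and for boundary cohomology. Finally, $T_{q,g}$ acts as $\sum_i\chi_{q,i}(g)$, for characters $\chi_{q,i}$ which on inertia are the diamond operators.

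By (L1), a minimal model of $C_Q$ has rank $\binom{l_0}{i}$ in degree $t-i$. Hence
$$H^t(C_Q)\cong T_Q:=\cO[\Delta_Q]/J_Q,$$
where \emph{$J_Q$ is generated by $l_0$ elements}. Each $T_{u,g}$ acts by an element of $T_Q$.

\subsection{The self-twists}
Let $\chi$ be a character of $G$. Multiplication by $\chi(\Frob_q)$ permutes the eigenvalues of $\bar R(\Frob_q)$. This defines an automorphism $w_\chi$ of $\Delta_Q$, of order dividing $3$.

\begin{lemma}\label{invariant}
The ideal $J_Q$ is generated by $l_0$ elements fixed by $w_\chi$. On $T_Q$ we have $w_\chi(T_{u,g})=\chi(g)^{\pm1}T_{u,g}$, with a fixed sign.
\end{lemma}

\begin{proof}
Since $\chi$ is unramified, $\chi\circ\det$ is a locally constant function on $X_K$. Multiplication by it preserves $\Pi$ and commutes with $\GL_N(F_\infty)$. It therefore acts on $H^*(C_\emptyset)$ through the line $(\Pi^\infty)^K$, by the same scalar in all degrees.

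At level $K_1(Q)$, compose this multiplication with the Hecke operator of the corresponding permutation matrix, and project to $C_Q$. We get a $w_\chi$-semilinear endomorphism of $C_Q$. The trace map is $S_N$-invariant modulo $\varpi$, so the endomorphism acts on $H^*(C_Q\otimes^L\F)$ by that scalar. It is thus an automorphism. This shows that $J_Q$ is stable and gives the formula for $T_{u,g}$.

Now $\mathrm{Tor}_0^{\cO[\Delta_Q]}(H^t(C_Q),\F)=H^t(C_Q\otimes^L\F)$, and $\mathrm{Tor}_1$ is a quotient of $H^{t-1}(C_Q\otimes^L\F)$. So $w_\chi$ acts trivially on $J_Q\otimes_{\cO[\Delta_Q]}\F$. Averaging gives invariant generators.
\end{proof}

\subsection{Galois pseudocharacters}\label{shift}
We shall use first-order deformations, so we cannot discard a nilpotent ideal.

\begin{proposition}\label{pseudo}
There is an FL pseudocharacter $\vartheta:G_F\to T_Q$ of dimension $N$, unramified outside $S$, $Q$ and $p$, such that $\vartheta(g)=T_{u,g}$ whenever $u$ is split and $g\in W_{F_u}$ has positive valuation.
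\end{proposition}

\begin{proof}
By Chebotarev it suffices to work over $A=T_Q/p^e$, and we may make unramified extensions of $\cO$. Let $\widetilde G=U(N,N)$ over $F^+$, with Siegel parabolic $P=MU$, where $M=\mathrm{Res}_{F/F^+}\GL_N$. Its locally symmetric space $\widetilde X$ has complex dimension $d=N^2f$.

\emph{Step 1: shifting the degree.} Fix a CM type $\Phi$. Since $f>N^2$, there is $\Phi_1\subset\Phi$ such that $j=d-N^2|\Phi_1|$ lies in $[t-f+2,t]$. Write an algebraic representation of $\widetilde G$ as $\widetilde V=\bigotimes_{\tau\in\Phi}V_\tau$, and let $\mathfrak u=\bigoplus\mathfrak u_\tau$ be the Lie algebra of $U$. Put
$$V'=\bigotimes_{\tau\notin\Phi_1}V_\tau^{\mathfrak u_\tau}\otimes\bigotimes_{\tau\in\Phi_1}\bigl(\wedge^{N^2}\mathfrak u_\tau^\vee\otimes(V_\tau)_{\mathfrak u_\tau}\bigr).$$
We can choose $\widetilde V$, independently of $p$, so that $V'=V_\lambda\otimes\prod_\tau\det_\tau^{a_\tau}$ for some integers $a_\tau$.

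Let $M_0,U_0$ be the points of $M,U$ over $\cO_{F^+}\otimes\Z_p$. Filtering $\widetilde V$ by the weights of the centre of $M$ gives a spectral sequence $\wedge^\bullet\mathfrak u^\vee\otimes\mathrm{gr}\,\widetilde V\Rightarrow H^\bullet(U_0,\widetilde V)$. At each $\tau$ the central weight of $V'$ is extreme. So for large $p$, the prime-to-$p$ centre of $M_0$ acts through the character of $V'$ on no other term. Hence $V'[-N^2|\Phi_1|]$ is a direct summand of $R\Gamma(U_0,\widetilde V)$.

Call $\theta:G_F\to(\cO/p^e)^\times$ \emph{admissible} if it has the following properties:
\begin{itemize}
\item its id\`ele class character cancels $\prod\tau^{a_\tau}$ on the units above $p$;
\item away from $p$ it ramifies only at split places outside $S\cup Q$;
\item at places above $\ell$, no ratio of Frobenius eigenvalues of $\bar R\bar\theta\oplus(\bar R\bar\theta)^{c\vee}\epsilon^{1-2N}$ equals $\ell$.
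\end{itemize}
By Grunwald--Wang and (L3) such $\theta$ exist, with auxiliary ramification avoiding any given finite set.

Let $K''\subset K_1(Q)$ be the kernel of the away-from-$p$ component of $\theta\circ\det$. In the localized cohomology of $V_\lambda$ on $X_{K''}$, take the invariants of the prime-to-$p$ part of the abelian group $K_1(Q)/K''$. By d\'evissage for its $p$-part, this summand has no boundary cohomology, vanishes above degree $t$, and surjects onto $H^t(C_Q)$ in degree $t$. Multiplication by $\theta\circ\det$ identifies it modulo $p^e$ with a summand $C'$ of $R\Gamma(X_{K''},V')$. So $A$, with Hecke action twisted by $\theta$, is a quotient of $H^t(C')$.

We claim that $H^t(C')$ is a Hecke-equivariant quotient of $H^j(C')$. The arithmetic group of each component of $X_{K''}$ has a normal subgroup $\Gamma^{\mathrm{der}}\times\Z^{f-1}$ of index prime to $p$. The second factor consists of central units, which act on $V'$ by a character. Its cohomology is computed by a Koszul complex $\wedge^\bullet\cO^{f-1}$. In a suitable basis $e_1,\dots,e_{f-1}$ the differential is multiplication by a multiple of $e_1$. By the K\"unneth formula, $H^*(X_{K''},V')$ is an induced module over the exterior algebra on $e_2,\dots,e_{f-1}$. These classes are pulled back by the determinant, so cup product with them commutes with Hecke operators. In a summand of an induced module, a class killed by all of $e_2,\dots,e_{f-1}$ is a multiple of their product. This applies to every class in $H^t(C')$, and $t-j\leq f-2$. The claim follows.

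Choose a level for $\widetilde G$ which is decomposed with respect to $P$, has Levi part $K''$, and is hyperspecial at $p$, at $\ell$ and outside the places mentioned above. (For neatness, pass to a subgroup of index prime to $p$.) The Siegel stratum is open in the Borel--Serre boundary $\partial\widetilde X$. Its cohomology, with or without compact support, contains that of $R\Gamma(U_0,\widetilde V)$ on $X_{K''}$ as a summand \cite[\S\S2.4, 4.2]{ACC}. As $C'$ has no boundary cohomology, $H^j(C')$ is a subquotient of $H^d(\partial\widetilde X,\widetilde V)$.

Localize at the generic maximal ideal of the Hecke algebra at $\ell$. Then $H^i(\widetilde X,\widetilde V/\varpi)=0$ for $i<d$, and $H^i_c(\widetilde X,\widetilde V/\varpi)=0$ for $i>d$ (\cite{CS,Kos}; see also \cite[\S2.2]{AHTW}). So the localized $H^d(\widetilde X,\widetilde V)$ is torsion-free and surjects onto $H^d(\partial\widetilde X,\widetilde V)$. Let $\widetilde T$ be the algebra of its endomorphisms generated by the analogues $\widetilde T_{u,g}$ of the $T_{u,g}$. We obtain a map $\widetilde T\to A$. If $\theta$ is unramified at $u$ and $u^c$, it sends
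\begin{equation}\label{sat}
\widetilde T_{u,g}\longmapsto\theta(g)T_{u,g}+\theta^c(g)^{-1}\epsilon(g)^{1-2N}T_{u^c,cg^{-1}c}.
\end{equation}

\emph{Step 2: characteristic zero.} We claim that $\widetilde T$ is reduced. By \cite{Fra,FS}, the complex cohomology of $\widetilde X$ is a direct sum of $(\mathfrak g,K)$-cohomology groups of spaces of automorphic forms. Each space is spanned by the Laurent coefficients of cuspidal Eisenstein series at one point. On it, the Bernstein centres and $Z(\mathfrak g)$ act through the completed local ring of the parameter space at that point. The infinitesimal character is regular, so $Z(\mathfrak g)$ has dense image in this ring. By Wigner's lemma $Z(\mathfrak g)$ acts on cohomology by scalars. Hence so do the Bernstein centres, which proves the claim.

Apply base change \cite{Shin} to the cuspidal support. Each eigensystem of $\widetilde T$ then comes from an isobaric sum of twists of regular algebraic cuspidal representations, unramified at $p$. By \S3.1 it has a crystalline Galois representation, with the weights of $\widetilde V$ and with traces $\widetilde T_{u,g}$. These traces form a pseudocharacter valued in $\widetilde T$, whose faithful algebra is a lattice in a crystalline representation. We thus get an FL pseudocharacter $\tilde\vartheta_\theta:G_F\to A$ of dimension $2N$ with the values \eqref{sat}.

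\emph{Step 3: separating the two halves.} Fix $\theta$. Let $\chi$ range over characters of order prime to $p$ such that $\theta\chi$ is admissible. On the open set $U_\chi=\{\chi\chi^c\neq1\}$ put
$$\vartheta_\chi=\theta^{-1}\,\frac{\tilde\vartheta_\theta-\chi^c\tilde\vartheta_{\theta\chi}}{1-\chi\chi^c}.$$
By \eqref{sat} this takes the values $T_{u,g}$. So the various $\vartheta_\chi$ agree on overlaps.

Take $\chi_1$ quadratic, ramified at a place $u_1$ but not at $u_1^c$, with $\theta$ unramified at both. Let $I_1$ be the normal closure of inertia at $u_1$ and $u_1^c$. Take $(\chi_2,u_2,I_2)$ similarly, with $\chi_2$ of any order, and with $\chi_1|_{I_2}$ and $\chi_2|_{I_1}$ trivial. Then $\vartheta_{\chi_1}$ is $I_2$-invariant and $\vartheta_{\chi_2}$ is $I_1$-invariant. Also $I_1U_{\chi_1}=I_2U_{\chi_2}=G_F$. It follows that $\vartheta_{\chi_1}$ extends uniquely to an $I_1$-invariant function $\vartheta$ on $G_F$, and that $\vartheta$ agrees with every such $\vartheta_{\chi_2}$. Any $g\in W_{F_u}$ of positive valuation lies in $U_{\chi_2}$ for some $\chi_2$ unramified at $u$ and $u^c$. Varying the auxiliary places, we see that $\vartheta$ has the stated values and ramification.

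By density, $\tilde\vartheta_{\theta\chi_1}$ is the sum of $\theta\chi_1\vartheta$ and its twisted conjugate dual. Pick $\gamma\in I_1$ with $\chi_1(\gamma)=-1$ and $\chi_1^c(\gamma)=1$, and put $\delta=(1-\gamma)/2$. Then $\tilde\vartheta_{\theta\chi_1}(g\delta h)=(\theta\chi_1\vartheta)(gh)$. So $\delta$ is a central idempotent of trace $N$ in the faithful algebra, and $\theta\chi_1\vartheta$ is an FL pseudocharacter of dimension $N$. Finally, $\theta\chi_1$ is FL.
\end{proof}

\section{Interpolating the Hecke action}

\subsection{Passage to the limit}
The prime $p$ is now fixed. Fix a non-principal ultrafilter on $\mathbb N$. From now on $Q$ denotes a sequence $(Q_i)$ of numbered Taylor--Wiles sets, of constant size $|Q|$, whose norms are $1$ modulo $p^i$.

Let $L/E(\mu_p)$ be the extension cut out by $\bar r,\bar r^c,\bar R,\bar R^c$. Let $\Gamma_{Q_i}$ be the Galois group over $F$ of the maximal pro-$p$ extension of $L$ unramified outside $S$, $Q_i$ and $p$. These groups have a bounded number of generators, so they are quotients of a single finitely generated free profinite group. Let $\Gamma=\Gamma_Q$ be their limit: its finite quotients are those which are quotients of $\Gamma_{Q_i}$ for almost all $i$. Let $\Gamma_E$ be the kernel of $\Gamma\to G$.

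For a finite module, $H^1(\Gamma,M)$ is the ultralimit of the $H^1(\Gamma_{Q_i},M)$, and likewise for the local groups. So \eqref{gw} and the reciprocity law hold for finite $\Gamma$-modules, and by the usual limit for $p$-adic representations. By Chebotarev, every Taylor--Wiles element of $\Gamma$ is the Frobenius of a new sequence $q$, and we can adjoin $q,q^c$ to $Q$.

Taking limits of generators of the ideals $J_{Q_i}$ gives
$$T_Q=\cO[[\Z_p^{N|Q|}]]/(f_1,\dots,f_{l_0}).$$
For a given $\chi$, we may take the $f_i$ to be $w_\chi$-invariant. Each finite quotient of $T_Q$ is a quotient of almost all $T_{Q_i}$. So we get an FL pseudocharacter $\vartheta:\Gamma\to T_Q$. Its values generate $T_Q$, since the diamond operators can be recovered from them.

Let $X_Q$ be the space of $\Qb$-points of $T_Q$, with the Zariski topology. For $\xi\in X_Q$ let $R_\xi$ be the semisimple representation with trace $\xi\circ\vartheta$. It is crystalline with the same weights as $R$. Let $x$ be the point given by $\Pi$. Every component of $X_Q$ has dimension at least
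\begin{equation}\label{lower}N|Q|-Nf+1.\end{equation}
If $Q\subset Q'$, then $X_Q$ is cut out in $X_{Q'}$ by $N|Q'\setminus Q|$ equations.

\begin{lemma}\label{strings}
For $\xi\in X_Q$ and $v\in\Sigma$ we have $\mu_{\max}(R_\xi|_v)=\mu_v^m$.
\end{lemma}

\begin{proof}
As $p$ is large, $R_\xi|_v$ is unipotently ramified. By (L2) we have $\mu_{\max}\preceq\mu_v^m$.

For the converse, work at a level at $v$ contained in both $K_v$ and the Iwahori subgroup. Let $\mathcal H$ be the quotient of the Hecke algebra of that level by the idempotents of those standard parahorics which fix no vector of $\Pi_v$. By (L1) and Nakayama's lemma, these idempotents kill the localized cohomology at each Taylor--Wiles level. So the Bernstein centre acts on $T_Q$ through its image in $\mathcal H$. Hence $R_\xi|_v$ has the same semisimplification as the parameter of some irreducible $\Pi'$ with no fixed vector under those parahorics.

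Let $\mu'$ be the monodromy type of $\Pi'$. Then $\Pi'$ has a fixed vector under the parahoric whose block sizes form the transpose of $\mu'$. The generic representation $\Pi_v$ has such a vector only if $\mu_v^m\preceq\mu'$. (For both facts see \cite{SZ} or \cite[\S2]{Mat}.) So $\mu_v^m\preceq\mu'\preceq\mu_{\max}(R_\xi|_v)$.
\end{proof}

\subsection{Induced points}
Let $Q$ be decomposed. Let $Z_Q\subset X_Q$ be the set of $\xi$ such that
\begin{itemize}
\item $R_\xi=\Ind_{\Gamma_E}^\Gamma\rho_\xi$, where $\bar\rho_\xi=\bar r\bar\psi$, and
\item $\mu_{\max}(\rho_\xi|_w)=\mu_v$ for all $w\mid v\in\Sigma$.
\end{itemize}
This set is closed. Indeed, the first condition says that $\Gamma_E$ commutes with the idempotent defined by the ramification in (P3).

Let $H_Q$ be the limit of the $p$-parts of the ray class groups of $E$ modulo $Q_i$. For a character $\eta$ of one of these groups, the automorphic induction of $\pi_E\otimes\psi\eta$ contributes to $H^t(C_{Q_i})$. In the limit we get a finite map $T_Q\to\cO[[H_Q]]$. It defines a closed family $Y\subset Z_Q$, containing $x$, on which $\rho=r\psi\eta$.

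Let $\Gamma'=\ker\bar r\subset\Gamma$, and choose the lifts $\tilde\sigma$ in $\Gamma'$. For $\xi\in Z_Q$, the \emph{blocks} $\rho_a$ of $\rho_\xi$ are its irreducible constituents under $\Gamma'\cap\Gamma_E$. Up to scalars this group acts through a pro-$p$ group. Since $p>n$ and the weights are regular, the blocks remain irreducible and pairwise distinct on every open subgroup. They are permuted by $\Gamma_E$. By (L2), the decomposition groups at $\Sigma_E$ preserve each of them.

Let $s(\xi)\leq n$ be the number of blocks. It is upper semicontinuous, and we write $s(W)$ for its generic value on an irreducible $W$. For $\sigma\in G$ put
$$M_{\xi,\sigma}=\bigoplus_a\Hom(\rho_a,\tilde\sigma\rho_a)\subset\Hom(\rho_\xi,\rho_\xi^\sigma),\qquad \cA_\sigma=\Ind_{\Gamma_E}^\Gamma M_{\xi,\sigma}.$$
With $R_a=\bigoplus_\sigma\tilde\sigma\rho_a$ we have $\bigoplus_\sigma\cA_\sigma=\bigoplus_a\End R_a$. This is a $\Gamma$-stable summand of $\End R_\xi$, and the trace form pairs $\cA_\sigma$ perfectly with $\cA_{\sigma^{-1}}$.

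\begin{lemma}\label{detect}
Let $\xi\in Z_Q$ and $0\neq\kappa\in H^1(\Gamma,\cA_{\sigma^{-1}}(1))$. There are a Taylor--Wiles element $g$ above $\sigma$ and an element $\alpha\in\cA_\sigma$ commuting with $R_\xi(g)$ such that $\tr(\alpha\kappa(g))\neq0$.
\end{lemma}

\begin{proof}
Let $\Gamma''$ be the kernel of $\Gamma\to\Gal(L(\mu_{p^\infty})/F)$, and let $\Gamma_\infty=\Gamma''\cap\ker R_\xi$. The Lie algebra of $\Gamma/\Gamma_\infty$ is reductive and acts semisimply on $\cA_{\sigma^{-1}}(1)$. It has no invariants there: for $\sigma=1$ take determinants, and for $\sigma\ne1$ use (P2). So $H^1(\Gamma/\Gamma_\infty,\cA_{\sigma^{-1}}(1))=0$. Hence $\kappa(\gamma)\neq0$ for some $\gamma\in\Gamma_\infty$. Choose $a$ such that the projector $e_a$ onto $R_a$ does not kill $\kappa(\gamma)$.

The group $\Gamma''$ contains the commutator subgroup of an open subgroup, so it acts irreducibly on each $\tilde\tau\rho_a$. For different $\tau$ these representations of $\Gamma''$ are non-isomorphic. Otherwise their Hodge--Tate weights would differ by a constant independent of the embedding, contrary to (P2).

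The element $g_\sigma$ of Corollary \ref{tw}, lifted to $\Gamma$, preserves each $R_a$. So the elements $e_aR_\xi(g)$, for $g\in g_\sigma\Gamma''$, span $e_a\cA_\sigma$. Choose such a $g$ so that $\alpha=e_aR_\xi(g)$ satisfies $\tr(\alpha\kappa(\gamma))\neq0$. Then one of $g$ and $\gamma g$ has the required property.
\end{proof}

\subsection{A dimension bound}
For $\xi\in Z_Q$ and $v\in\Sigma$, put $c_v(\xi)=0$ if $\rho_\xi|_w$ is generic for all $w\mid v$. Otherwise put $c_v(\xi)=2$ if, for some $w\neq w'$ above $v$, an eigenvalue of $\rho_\xi(\Frob_w)$ is $q_v$ times an eigenvalue of $\rho_\xi(\Frob_{w'})$. In the remaining case put $c_v(\xi)=1$.

The function $c_v$ is upper semicontinuous. Indeed, in a semisimple representation an element $b$ of the group algebra has rank less than $j$ if and only if $\tr\wedge^j(bb')=0$ for all $b'$, as in \cite{Var}.

\begin{proposition}\label{dim}
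After enlarging the decomposed set $Q$, every closed irreducible $W\subset Z_Q$ containing $x$ satisfies
$$\dim W\leq N|Q|-Nf+n-\sum_{v\in\Sigma}c_v(W).$$
\end{proposition}

\begin{proof}
Call $\xi$ \emph{controlled} if no non-zero class in $H^1(\Gamma,\cA_1(1))$ is both crystalline at $p$ and trivial at $Q$. By Lemma \ref{detect} with $\sigma=1$, any finite set of points becomes controlled after enlarging $Q$.

First suppose that $W$ contains a controlled point $\xi$ with $s(\xi)=s(W)$. Let $A$ be the completed local ring of $W$ at $\xi$; it is reduced. Since $s(\xi)=s(W)$, the image of $A[\Gamma'\cap\Gamma_E]$ in the faithful algebra of $\tr\rho$ is a product of matrix algebras over $A$, one for each block. The group $\Gamma_E$ permutes the factors. So $A$ is a quotient of the ring classifying crystalline deformations of one block from each orbit, as a representation of its stabilizer. This deformation problem has coefficient module $M_{\xi,1}$ for $\Gamma_E$, or equivalently $\cA_1$ for $\Gamma$.

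Frame the problem above $S$. The local lifting rings are equidimensional, of the dimension of the framing group, and generic representations are dense in them \cite[\S1.3]{BLGGT}. At $v\in\Sigma$, the locus where some $\rho|_w$ is non-generic is nowhere dense. It is stable under independent unramified twists of the $\rho|_w$, so a relation between eigenvalues at two different places cuts its dimension further. Hence the local rings can be replaced by quotients of total codimension at least $\sum c_v(W)$. Counting generators over them gives
$$\dim A\leq h^1_{\mathrm{str}}+\sum_{u\in S}h^0(F_u,\cA_1)-\sum_vc_v(W),$$
where $h^1_{\mathrm{str}}$ counts classes in $H^1(\Gamma,\cA_1)$ which are crystalline at $p$ and trivial at $S$.

We apply \eqref{gw}. The dual group vanishes, and $h^0(\cA_1)\leq n$. Each place of $Q$ contributes at most $N$. The weights of $\cA_1$ at each embedding are symmetric, with $0$ occurring $N$ times, so the places above $p$ and $\infty$ together contribute $-Nf$. The bound follows in this case.

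In general, fix $\underline c=(c_v)$, and let $Z_Q(s)$ be the closed set where $s(\xi)\geq s$ and all $c_v(\xi)\geq c_v$. By Krull's theorem, $e_s(Q)=\dim_xZ_Q(s)-N|Q|$ does not increase when $Q$ is enlarged. We show, by descending induction on $s$, that $e_s(Q)\leq b:=n-Nf-\sum c_v$ for $Q$ large enough. For $s>n$ the set is empty.

Suppose the bound holds for $s+1$ but never for $s$. Enlarge $Q$ so that $e_s(Q)>b$ is minimal. The components $W_i$ of $Z_Q(s)$ through $x$ of maximal dimension do not lie in $Z_Q(s+1)$. Choose $\xi_i\in W_i$ with $s(\xi_i)=s$, and choose $Q'\supset Q$ controlling all the $\xi_i$. By minimality, $Z_{Q'}(s)$ has a component $W'$ through $x$ of dimension $N|Q'|+e_s(Q)$. By Krull's theorem $W'$ contains some $W_i$. The first case now applies to $W'$ and gives $e_s(Q)\leq b$, a contradiction.

There are finitely many $\underline c$, so the case $s=1$ proves the proposition.
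\end{proof}

\section{Selmer groups}

In this section $Q$ is decomposed and $\sigma\neq1$. Consider FL $\Gamma_E$-modules $M$ whose residual constituents occur in $\End(\bar r)\otimes\bar\psi^{\sigma-1}$. They have no local cohomology above $Q$. By (P3), neither $M$ nor $M^\vee(1)$ has invariants.

Let $\Sel(M)\subset H^1(\Gamma_E,M)$ be the group of classes which are crystalline at $p$. Let $\Sel^\perp(M)\subset H^1(\Gamma_E,M^\vee(1))$ be the dual Selmer group; its classes are trivial at $S$. By (P2), exactly half of all the Hodge--Tate weights of $M$ are negative. So \eqref{gw} and (L3) give
\begin{equation}\label{euler}
\dim\Sel(M)=\dim\Sel^\perp(M)+\sum_{w\in\Sigma_E}h^2(E_w,M).
\end{equation}

\subsection{Determinants}

\begin{lemma}\label{square}
There is a square matrix $\phi_\sigma\in M_h(\cO[[\Gamma_E]])$ such that $\Sel(M)=\ker(\phi_\sigma|M^h)$ for all these modules $M$.
\end{lemma}

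\begin{proof}
It suffices to treat finite $M$. These are the finite modules over a semilocal profinite quotient $\mathcal E$ of $\cO[[\Gamma_E]]$. The functor $\Sel$ is left exact with finite values, so it equals $\Hom_{\mathcal E}(P,-)$ for a finitely generated $P$.

It is also $H^1$ of a Selmer complex which is exact in $M$. Hence $\mathrm{Ext}^1_{\mathcal E}(P,M)$ embeds in $H^2$ of that complex. By Poitou--Tate duality, the dimension of this $H^2$ is the right side of \eqref{euler}. So $\dim\mathrm{Ext}^1(P,M)\leq\dim\Hom(P,M)$ for every simple $M$.

It follows that, in a minimal projective presentation $P_1\to P_0\to P$, the module $P_1$ is isomorphic to a summand of $P_0$. So $P$ is the cokernel of an endomorphism of $P_0$. Adding the identity of a complement makes it the cokernel of an endomorphism of a free module.
\end{proof}

Put $\cL(M)=\det(\phi_\sigma|M^h)$. This is multiplicative in exact sequences. Over a finite or $p$-adic field, it vanishes exactly when $\Sel(M)\neq0$.

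\subsection{Twisting}

\begin{proposition}\label{twist}
For $Q$ large enough, $H_Q$ is a free $\Z_p$-module, and the $\Frob_w$, $w\in\Sigma_E$, form part of a basis. Moreover, let $H$ be a quotient obtained by identifying some of the $\Frob_w$ with one another, and let $\eta$ be its universal character. If $\Frob_w\neq\Frob_{\sigma w}$ in $H$ for all $w\in\Sigma_E$, then $\cL(\End(r)\otimes(\psi\eta)^{\sigma-1})\in\cO[[H]]$ is not divisible by $\varpi$.
\end{proposition}

\begin{proof}
The group $\Gal(L/E(\mu_p))$ has a faithful semisimple representation of bounded dimension. For large $p$ it therefore has no quotient of order $p$ \cite{Gur}. So a non-zero class in $H^1(E,\mu_p)$ stays non-zero over $L(\mu_{p^\infty})$. We can thus choose $Q$ so that the classes unramified outside $S$ and $p$ inject into the local groups above $Q$. The first assertion then follows from Poitou--Tate duality for $\Z/p^e$.

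Now fix $\sigma$ and an absolutely irreducible constituent $M$ of $\End(\bar r)\otimes\bar\psi^{\sigma-1}$. Let $(c_j)$ and $(\kappa_l)$ be cocycles forming bases of the classes in $H^1(E,M)$ and $H^1(E,M^\vee(1))$ which are crystalline at $p$ and unramified elsewhere. By \eqref{gw} the two bases have the same size. The class $c_j\cup\kappa_l$ is everywhere locally trivial, so $c_j\cup\kappa_l=db_{jl}$ for a cochain $b_{jl}$. Let $S'$ be a finite $G$-stable set of places, containing those above $S$ and $p$, outside which the $b_{jl}$ are unramified.

Let $\nu:G_E\to\F$ be a homomorphism which is locally trivial at $S'$ and ramified only above decomposed Taylor--Wiles primes. At each ramified place $u$, write $c_j|_u=d\alpha_{j,u}$ with $\alpha_{j,u}\in M$. Put
$$\beta_{jl}(\nu)=\sum_u\mathrm{inv}_u\bigl(\nu\cup(b_{jl}-\alpha_{j,u}\cup\kappa_l)\bigr).$$
Suppose $c=\sum x_jc_j$ lifts to a cocycle $c+zc'$ with values in $M[z]/z^2\otimes(1+z\nu)$, satisfying the same local conditions away from the Taylor--Wiles primes. Then $dc'=-\nu\cup c$, so $c'\cup\kappa_l-\sum_jx_j\,\nu\cup b_{jl}$ is a $2$-cocycle. Its local invariants vanish except at the places $u$. At such a place, $c'-\sum_j x_j\,\nu\cup\alpha_{j,u}$ is a coboundary. Reciprocity gives
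\begin{equation}\label{bock}\sum_jx_j\beta_{jl}(\nu)=0\quad\text{for all }l.\end{equation}

We claim that the matrices $\beta(\nu^\sigma-\nu)$ span all matrices, even if we only use primes of norm $1$ modulo $p^i$. Let $(t_{jl})\neq0$ and put $b=\sum t_{jl}b_{jl}$. For $g,h\in G_{L(\mu_{p^i})}$ we have
$$b([g,h])=\pm\sum t_{jl}\bigl(\langle c_j(g),\kappa_l(h)\rangle-\langle c_j(h),\kappa_l(g)\rangle\bigr).$$
The group $I_0$ has central image in $\Gal(L(\mu_{p^i})/E)$. Since $\sigma$ has order $3$, it acts on $M$, on $M^\vee(1)$ and on their $\sigma$-conjugates by four distinct non-trivial characters. So our cocycles and their conjugates restrict to independent homomorphisms on $G_{L(\mu_{p^i})}$, in the sense that their joint image spans the whole target over $\F$. Hence there is a commutator $g_0$ in this group with $b(g_0)\neq b(\tilde\sigma g_0\tilde\sigma^{-1})$.

Let $g_1\in G_E$ be a Taylor--Wiles element. Choose places $u,u'$ of $E$ with Frobenius $g_1$ and $g_1g_0$ in a large finite Galois extension of $F^+$. Classes in $H^1(E,\mu_p)$ unramified outside $S'$ take the same value at these two elements. By duality, there is $\nu:G_E\to\F_p$, locally trivial at $S'$ and ramified exactly at $u$ and $u'$, with opposite residues there. All $c_j$ and $\kappa_l$ vanish on $g_0$ and its conjugates. So $\sum t_{jl}\beta_{jl}(\nu^\sigma-\nu)$ is a non-zero multiple of $b(\tilde\sigma g_0\tilde\sigma^{-1})-b(g_0)$. This proves the claim.

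The number of primes used does not depend on $i$. So after enlarging $Q$ there is $\nu:H_Q\to\F$, killing the $\Frob_w$, such that $\beta(\nu^\sigma-\nu)$ is invertible. Choose $\eta_z:H\to\F[[z]]^\times$ with $\eta_z\equiv1+z\nu$ modulo $z^2$ and $\eta_z^{\sigma-1}(\Frob_w)\neq1$ for all $w\in\Sigma_E$.

Every class in $\Sel(M[[z]]\otimes\eta_z^{\sigma-1})$ is unramified at $S$. At $\Sigma_E$ this is because $H^1(I_w,M)[[z]]\otimes\eta_z^{\sigma-1}$ has no Frobenius invariants; elsewhere it follows from (L3). By \eqref{bock} the class is zero modulo $z$, so it is $z$ times another Selmer class. Hence the Selmer group vanishes, and $\cL(M\otimes\eta^{\sigma-1})\neq0$ in the domain $\F[[H]]$. Now take the product over the constituents $M$. All these properties persist when $Q$ is enlarged.
\end{proof}

\subsection{Vanishing of the dual Selmer group}

\begin{proposition}\label{flach}
Let $W\subset Z_Q$ be closed and irreducible, and let $\chi$ be a character of $G$. Suppose that at some $y\in W$
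\begin{equation}\label{open}
\Sel(\Hom(\rho_y,\rho_y^\tau))=0\quad\text{whenever }\chi(\tau)\neq1.
\end{equation}
If $\chi(\sigma)\neq1$, then $\Sel^\perp(M_{\xi,\sigma})=0$ for every $\xi\in W$ with $s(\xi)=s(W)$.
\end{proposition}

\begin{proof}
Let $\kappa$ be a non-zero class, viewed in $H^1(\Gamma,\cA_{\sigma^{-1}}(1))$. Take $g$ and $\alpha$ from Lemma \ref{detect}. Let $Q'=Q\cup\{q,q^c\}$, where $\Frob_q=g$. Scale $\alpha$ so that its eigenvalues $\alpha_1,\dots,\alpha_N$ on the eigenlines of $R_\xi(g)$ lie in $\cO$.

The operator which acts on $\tilde\tau\rho_\xi$ by $\chi(\tau)$ permutes these eigenlines by $w_\chi$, and it conjugates $\alpha$ to $\chi(\sigma)\alpha$. So $(\alpha_i)$ is an eigenvector of $w_\chi$ with eigenvalue $\omega\neq1$.

Let $\varepsilon^2=0$. Map $\cO[[\Z_p^{N|Q'|}]]$ to $T_Q[\varepsilon]$ by sending the diamond generators at $q$ to $1+\alpha_i\varepsilon$ and those at $q^c$ to $1$. This map is $w_\chi$-equivariant for a non-trivial scaling of $\varepsilon$. The relations of $T_{Q'}$ are invariant (Lemma \ref{invariant}), so they map into $T_Q$, where they vanish. We obtain an FL pseudocharacter $\vartheta+\varepsilon\vartheta'$ of $\Gamma_{Q'}$, defined over all of $T_Q[\varepsilon]$.

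Fix a Taylor--Wiles element of $\Gamma_E$. Its eigenvalues give orthogonal idempotents $e_1,\dots,e_N$ in the faithful algebra. On the open set of $W$ where $s=s(W)$, the irreducible constituents $R_I$ of the representation of $\Gamma$ correspond to one fixed partition of $\{1,\dots,N\}$. Put $e_I=\sum_{i\in I}e_i$. We claim that
\begin{equation}\label{nocycle}
\vartheta'(e_Ihe_Jh')=0\ \text{ on }W\qquad(I\neq J,\ h,h'\in\Gamma_{Q'}).
\end{equation}
Condition \eqref{open} is open, by Lemma \ref{square}. So it suffices to check \eqref{nocycle} at a point $y$ which satisfies \eqref{open} and has $s(y)=s(W)$.

Let $\cB$ be the faithful algebra over $\Qb[\varepsilon]$ at $y$, and let $\mathfrak r$ be its radical. Then $\cB/\mathfrak r=\prod\End R_I$, each $e_I\cB e_I$ is a matrix algebra over $\Qb[\varepsilon]$, and $\varepsilon\mathfrak r=0$ \cite[\S1.4]{BC}. By Lemma \ref{invariant}, $\cB$ has an automorphism which multiplies $h\in\Gamma_{Q'}$ by $\chi(h)$ and multiplies $\varepsilon$ by a non-trivial cube root of unity. On $\cB/\mathfrak r$ it is conjugation by $\sum_i\chi(\tau_i)e_i$, where the line $e_i$ lies in $\tilde\tau_i\rho_y$. Dividing by this inner automorphism gives an action of $\Z/3$ on $\cB$ which fixes the $e_i$ and $\cB/\mathfrak r$, but not $\varepsilon$.

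Let $I\neq J$. A non-invariant eigenfunctional on $e_I(\mathfrak r/\mathfrak r^2)e_J$ would give a non-split crystalline extension of $R_J$ by $R_I$. Its class would lie in the cohomology of $\bigoplus_{\chi(\tau)\neq1}\Ind\Hom(\rho_y,\rho_y^\tau)$. It would be trivial at $q$ and $q^c$, where $R_I$ and $R_J$ have no eigenvalue in common. This contradicts \eqref{open}.

Now $e_I\cB e_J$ is spanned by products of lifts of elements of these off-diagonal spaces, because $e_I\mathfrak re_I\subset\varepsilon\cB$ and $\varepsilon\mathfrak r=0$. So $\Z/3$ acts trivially on it. On the other hand, $e_I\cB e_J\cB e_I$ lies in $\varepsilon e_I\cB e_I$, which has no invariants. Hence it is zero, and \eqref{nocycle} follows.

By \eqref{nocycle}, the $e_I$ are also central in the faithful algebra at $\xi$. So at $\xi$, $\vartheta+\varepsilon\vartheta'$ is the trace of a crystalline deformation $(1+\varepsilon c)R_\xi$. The cocycle $c$ is unramified at $q^c$ and has residue $\alpha$ at $q$. Project $c$ to $\cA_\sigma$ and pair it with $\kappa$. The local pairings vanish at $p$, $S$, $Q$ and $q^c$. At $q$ the pairing is $\pm\tr(\alpha\kappa(g))\neq0$. This contradicts reciprocity.
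\end{proof}

\section{Bounding the monodromy from below}

Fix a decomposed $Q$ for which Propositions \ref{twist} and \ref{dim} hold. Then $Y$ is irreducible.

\subsection{In characteristic zero}

\begin{proposition}\label{charzero}
For all $v\in\Sigma$ we have $\mu(r|_v)=\mu_v$.
\end{proposition}

\begin{proof}
Let $W_0$ be a component of $X_Q$ containing $Y$. We first check that $W_0\subset Z_Q$. By Proposition \ref{twist}, a general $y\in Y$ has $\Sel(\Hom(\rho_y,\rho_y^\tau))=0$ for all $\tau\neq1$. So there are no crystalline extensions between constituents of different conjugates of $\rho_y$. The image of the group algebra of $\Gamma_E$ in the faithful algebra of $\vartheta$, completed at $y$, therefore splits into $m$ factors. This gives the first condition defining $Z_Q$.

At a general point of $Y$, and hence of $W_0$, no eigenvalue of $\rho(\Frob_w)$ is $q_v$ times an eigenvalue of $\rho(\Frob_{w'})$, for $w\neq w'$ above $v$. So $\mu_{\max}(R_\xi|_v)$ is the union of the $\mu_{\max}(\rho_\xi|_w)$. Each of these is $\preceq\mu_v$ by (L2). Lemma \ref{strings} then gives the second condition.

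Suppose the proposition fails. Then it fails at $7n$ or more places of $\Sigma$, which we call \emph{deficient}. Let $\sigma_1,\dots,\sigma_k$ be a basis of $G$, with dual basis $\chi_1,\dots,\chi_k$. We shall construct distinct deficient places $v_1,\dots,v_k$, places $w_j\mid v_j$ of $E$, and closed irreducible sets $W_0\supset W_1\supset\dots\supset W_k$ such that:
\begin{enumerate}
\item $W_j$ contains the irreducible subfamily $Y_j\subset Y$ defined by $\eta^{\sigma_i-1}(\Frob_{w_i})=1$ for $i\leq j$;
\item $\dim W_j\geq\dim W_{j-1}-1$;
\item either $s(W_j)>s(W_{j-1})$, or $c_{v_j}(W_j)=2$.
\end{enumerate}
Given (1) and (2), the bound \eqref{lower} and Proposition \ref{dim} yield
\begin{equation}\label{count}\sum_vc_v(W_j)\leq n-1+j.\end{equation}
The first alternative in (3) occurs at most $n-1$ times. So $2(k-n+1)\leq n-1+k$, which is false for $k=3n$.

It remains to construct $W_j$ from $W=W_{j-1}$. Write $\sigma=\sigma_j$. By \eqref{count} there is a new deficient place $v_j$ with $c_{v_j}(W)=0$. Let $w_j$ be any place above it. Write $\cO_W$ for the domain quotient of $T_Q$ defining $W$. Let $\rho_a$ be the blocks at the generic point, defined over a finite extension of $\mathrm{Frac}\,\cO_W$, and let $M=\bigoplus_a\Hom(\rho_a,\tilde\sigma\rho_a)$. The determinant $\cL(M)$ lies in the normalization of $\cO_W$ in that extension, which is finite over $\cO_W$. Let $D\subset W$ be the image of its zero locus. By Krull's theorem, each component of $D$ has codimension at most one.

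We claim that $Y_j\subset D$. Let $y=r\psi\eta$ be a point of $Y_j$, and specialize along a valuation centred at $y$. The blocks specialize to the summands $r_a\psi\eta$ of a decomposition $r=\bigoplus r_a$, which is stable under the decomposition groups above $v_j$. Up to semisimplification, $M$ specializes to $\bigoplus_a\End(r_a)\otimes(\psi\eta)^{\sigma-1}$.

If every $r_a|_{w_j}$ were generic, we would have
$$\mu(\rho_a|_{w_j})\preceq\mu_{\max}(r_a|_{w_j})=\mu(r_a|_{w_j})\quad\text{for all }a.$$
Since $c_{v_j}(W)=0$, this would give $\mu_{v_j}\preceq\mu(r|_{v_j})$, although $v_j$ is deficient. So $H^2(E_{w_j},\End r_a)\neq0$ for some $a$. The character $(\psi\eta)^{\sigma-1}$ is trivial at $w_j$, by (P1) and the definition of $Y_j$. By \eqref{euler}, the specialization of $\cL(M)$ vanishes. This proves the claim.

Let $W_j$ be a component of $D$ containing $Y_j$. Then (1) and (2) hold. For (3), suppose that $s(W_j)=s(W)$, and let $\xi$ be a general point of $W_j$. Then $M$ specializes to $M_{\xi,\sigma}$, so $\Sel(M_{\xi,\sigma})\neq0$. By Proposition \ref{twist}, a general point of $Y_{j-1}\subset W$ satisfies \eqref{open} for $\chi_j$. So $\Sel^\perp(M_{\xi,\sigma})=0$ by Proposition \ref{flach}. Thus \eqref{euler} gives $H^2(E_w,M_{\xi,\sigma})\neq0$ for some $w\in\Sigma_E$.

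This forces a relation between the Frobenius eigenvalues of $\rho_\xi$ at two places which differ by $\sigma$. Away from $v_j$, no such relation holds at a general point of $Y_j$. So $w\mid v_j$. Also $R_\xi|_{v_j}$ is not generic. By Lemma \ref{strings} its type is not $\mu_{v_j}^m$, so $\rho_\xi$ is non-generic at some place above $v_j$. Hence $c_{v_j}(W_j)=2$.
\end{proof}

\subsection{In characteristic $p$}

\begin{proposition}\label{charp}
For all $v\in\Sigma$ we have $\mu(\bar r|_v)=\mu_v$.
\end{proposition}

\begin{proof}
Let $r_a\psi$ be the blocks of $\rho_x$. Let $\Gamma^0\subset\Gamma_E$ be the open normal subgroup preserving each of them. It contains the decomposition groups above $v$, and $\bar r|_{\Gamma^0}=\bigoplus\bar r_a$ by Clifford's theorem.

If every $\bar r_a|_v$ is generic, then $\mu(\bar r_a|_v)=\mu_{\max}(\bar r_a|_v)\succeq\mu(r_a|_v)$, and we are done by Proposition \ref{charzero} and (L2). So suppose that some $\bar r_a|_v$ is not generic. Fix $\sigma\neq1$ and consider
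$$\cL=\cL\Bigl(\bigoplus_a\End(r_a)\otimes(\psi\eta)^{\sigma-1}\Bigr)\in\cO[[H_Q]].$$
Some residual constituent of this module has non-zero $H^2$ above $v$. So $\cL$ is not a unit, by \eqref{euler}. It divides the determinant of Proposition \ref{twist}, so it is not divisible by $\varpi$. Since $\cO[[H_Q]]$ is a power series ring, $\cL$ vanishes at some $\Qb$-point. This gives $\xi\in Y$ with $\Sel(M_{\xi,\sigma})\neq0$.

The function $s$ is constant on $Y$. So Propositions \ref{twist} and \ref{flach}, with $W=Y$, give $\Sel^\perp(M_{\xi,\sigma})=0$. For each $v'\in\Sigma$, Proposition \ref{charzero} shows that $R_\xi|_{v'}$ has type $\mu_{v'}^m$. It is therefore generic, by Lemma \ref{strings}. The right side of \eqref{euler} thus vanishes, a contradiction.
\end{proof}

\subsection{Proof of Theorem 1}
We return to the original field $F$. At places where $\pi$ is unramified, the theorem follows from \eqref{varma}. Let $v$ be one of the finitely many other places. The Jordan type of the monodromy is unchanged by base change, and $\bar r$ stays semisimple under successive Galois base changes. So by Propositions \ref{charzero} and \ref{charp}, the monodromy operators of $\bar r|_v$, of $r|_v$ and of $\rec(\pi_v)$ have the same Jordan type.

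The monodromy of the generic parameter $\rec(\pi_v)$ lies in the open orbit, and no other orbit has the same Jordan type. Hence \eqref{varma} is an isomorphism.

Let $\Lambda$ be a stable lattice. For large $p$, inertia acts on it through the product of $\Z_p$ and a finite group of order prime to $p$. Decompose $\Lambda$ into isotypic parts for this finite group. On each part, the rank of each power of the monodromy can only drop in passing from $r$ to the reduction of $\Lambda$, and again in passing to $\bar r$. The total ranks do not drop, so none of these ranks drops. This gives the assertion about $\bar r$.

It also shows that all powers of the monodromy have saturated image on each isotypic part of $\Lambda$. So the monodromy has a Jordan basis over $\overline{\Z}_p$ on each multiplicity space, and $\Lambda|_{I_v}\cong\bigoplus_i\theta_i\otimes J_{m_i}$. \qed

\medskip
Corollary 2 follows, because the Swan conductor and the dimension of the inertia invariants of $\bigoplus_i\theta_i\otimes J_{m_i}$ are the same over $\Qb$ and over $\overline{\F}_p$.

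\begin{thebibliography}{BLGGT}\small
\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).
\bibitem[ACC+]{ACC} P. Allen et al., Potential automorphy over CM fields, Ann. of Math. 197 (2023).
\bibitem[AHTW1]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, Local-global compatibility of automorphic Galois representations over CM fields at $p$, arXiv:2607.11763.
\bibitem[AHTW2]{AHTW2} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations, arXiv:2607.11769.
\bibitem[AN]{AN} P. Allen, J. Newton, Monodromy for some rank two Galois representations over CM fields, arXiv:1901.05490.
\bibitem[BC]{BC} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
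\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, Ann. of Math. 179 (2014).
\bibitem[Car]{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. 161 (2012).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, Modularity lifting beyond the Taylor--Wiles method, Invent. Math. 211 (2018).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, Publ. Math. IH\'ES 108 (2008).
\bibitem[Clo]{Clo} L. Clozel, Motifs et formes automorphes, in \emph{Automorphic forms, Shimura varieties, and $L$-functions} I (1990).
\bibitem[CS]{CS} A. Caraiani, P. Scholze, On the generic part of the cohomology of non-compact unitary Shimura varieties, Ann. of Math. 199 (2024).
\bibitem[Fla]{Fla} M. Flach, A finiteness theorem for the symmetric square of an elliptic curve, Invent. Math. 109 (1992).
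\bibitem[Fra]{Fra} J. Franke, Harmonic analysis in weighted $L_2$-spaces, Ann. Sci. \'ENS 31 (1998).
\bibitem[FS]{FS} J. Franke, J. Schwermer, A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups, Math. Ann. 311 (1998).
\bibitem[Gur]{Gur} R. Guralnick, Small representations are completely reducible, J. Algebra 220 (1999).
\bibitem[Har]{Har} M. Harris, Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications, in \emph{Algebra, arithmetic, and geometry} II (2009).
\bibitem[Hev]{Hev} B. Hevesi, Local-global compatibility at $p\neq\ell$ for torsion automorphic forms, arXiv:2606.31698.
\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, On the rigid cohomology of certain Shimura varieties, Res. Math. Sci. 3 (2016).
\bibitem[HM]{HM} D. Helm, G. Moss, Converse theorems and the local Langlands correspondence in families, Invent. Math. 214 (2018).
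\bibitem[JS]{JS} H. Jacquet, J. Shalika, On Euler products and the classification of automorphic representations I, Amer. J. Math. 103 (1981).
\bibitem[Kos]{Kos} T. Koshikawa, On the generic part of the cohomology of local and global Shimura varieties, preprint (2021).
\bibitem[KT]{KT} C. Khare, J. Thorne, Potential automorphy and the Leopoldt conjecture, Amer. J. Math. 139 (2017).
\bibitem[Mat]{Mat} K. Matsumoto, On the potential automorphy and the local-global compatibility for the monodromy operators at $p\neq l$ over CM fields, arXiv:2312.01551.
\bibitem[MR]{MR} B. Mazur, K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010).
\bibitem[NT]{NT} J. Newton, J. Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, J. Eur. Math. Soc. 25 (2023).
\bibitem[Rib]{Rib} K. Ribet, On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms, Invent. Math. 100 (1990).
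\bibitem[Sch1]{Sch} P. Scholze, On torsion in the cohomology of locally symmetric varieties, Ann. of Math. 182 (2015).
\bibitem[Sch2]{Sch2} P. Scholze, On the $p$-adic cohomology of the Lubin--Tate tower, Ann. Sci. \'ENS 51 (2018).
\bibitem[Shin]{Shin} S. W. Shin, On the cohomological base change for unitary similitude groups, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).
\bibitem[Swe]{Swe} N. Sweeting, Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory, preprint (2020).
\bibitem[SZ]{SZ} P. Schneider, E.-W. Zink, $K$-types for the tempered components of a $p$-adic general linear group, J. Reine Angew. Math. 517 (1999).
\bibitem[TY]{TY} R. Taylor, T. Yoshida, Compatibility of local and global Langlands correspondences, J. Amer. Math. Soc. 20 (2007).
\bibitem[Var]{Var} I. Varma, Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$, arXiv:1411.2520.
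\bibitem[Yang]{Yang} Y. Yang, An ordinary rank-two case of local-global compatibility for automorphic representations of arbitrary weight over CM fields, preprint (2021).
\end{thebibliography}
\end{document}
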